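\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\kk}{\mathfrak k}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\E}{\mathbb E}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Lip}{\operatorname{Lip}}

\begin{document}
\title{The Structure of Noncommutative\\ Compact Homogeneous Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let a Lie group $G$ act on a von Neumann algebra $M$. A basis $X_1,\dots,X_n$ of the Lie algebra $\g$ acts on the standard Hilbert space $L^2(M)$. With selfadjoint Clifford matrices $\gamma_j$ one can form
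\[
D=\sum_j iX_j\otimes\gamma_j .
\]
This operator has bounded commutators with the differentiable elements of $M$. So it defines a spectral triple exactly when its resolvent is compact, and one may then regard $M$ as a noncommutative compact homogeneous space. Rieffel \cite{Ri2} studied $D$ for compact $G$. Chakraborty and Sinha \cite{CS} put it forward as a general recipe for trace preserving actions, and proved that it works for the quantum Heisenberg manifolds of \cite{Ri1}. Gabriel and Grensing \cite{GG} proved that it works for all ergodic actions of compact Lie groups, using the theorem of H\o egh-Krohn, Landstad and St\o rmer \cite{HLS}. Other deformations of homogeneous spaces are studied in \cite{LR,Li}. It is natural to ask which spaces the recipe can produce. For ergodic actions the answer is known when $G$ is compact abelian \cite{OPT} or $SU(2)$ \cite{Wa}. The question includes the problem, posed in \cite{HLS}, whether a compact simple Lie group can act ergodically on a II$_1$ factor; see \cite[Section 1]{NT}.

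We answer the question for all Lie groups, assuming neither ergodicity nor an invariant state. \emph{The operator $D$ has compact resolvent if and only if $M$ is a finite direct sum of homogeneous bundles over compact manifolds $G/H$ whose fibres are, up to Morita equivalence and inner derivations, quantum nilmanifolds} (Theorem \ref{main}). A quantum nilmanifold is a finite tower of noncommutative principal torus bundles, homogeneous under a nilpotent group. Noncommutative tori and quantum Heisenberg manifolds are towers of height one and two. The central step is to show that, on a factor, the stable term of the lower central series of $\g$ acts by inner derivations (Theorem \ref{nil}). It follows that $M$ is always finite and injective, which extends the theorem of \cite{HLS} to noncompact groups. It also follows that a simply connected group gives a spectral triple on some infinite dimensional factor if and only if $\dim\g/[\g,\g]\ge2$. In particular the problem from \cite{HLS} has a negative answer.

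Several older ideas enter the proof. The central step is modelled on the commutator argument of Zassenhaus and Auslander for discrete subgroups \cite[Chapter VIII]{Ra}, with almost central elements of $M$ in place of lattice elements. Obtaining a trace from polynomial growth goes back to \cite{HLS} and \cite{Co}. We also use De Giorgi's iteration, the passivity argument of Pusz and Woronowicz \cite{PW}, and an eigenfunction argument in the manner of Conze and Lesigne \cite{CL}.

The sections are arranged as follows. In section 2 we prove that $M$ is finite, and in section 3 we reduce to factors. Section 4 contains the estimates needed later. In section 5 we show that the frequencies of almost central elements are constrained by the lower central series. In section 6 we construct enough such elements to deduce nilpotency. The structure theorem is proved in section 7, and its consequences are drawn in section 8.

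\section{Elliptic actions}

Groups are second countable, von Neumann algebras have separable predual, and actions are continuous. The letters $C,c$ denote positive constants which may change from line to line.

\medskip\noindent{\bf Notation.} Let $\alpha$ be the action and $U$ its canonical implementation on $L^2(M)$ \cite{Ha1}. For $\psi\in M_*$ put $g\psi=\psi\circ\alpha_g^{-1}$. For $w\in L^1(G)$ put $\alpha(w)=\int w(g)\alpha_g\,dg$, and similarly $U(w)$. Declare the $X_j$ orthonormal. For $g$ in the identity component $G^0$, let $|g|$ be the distance to $e$ in the left invariant metric, and let $V_r=\{g:|g|\le r\}$. For $r\le1$ let $w_r\le Cr^{-n}$ be a smooth probability density supported in $V_r$. Fix $\kappa$ such that $\|\Ad g\|\le e^{\kappa|g|}$ and $\int_{G^0}e^{-\kappa|g|/2}dg<\infty$. Let $f$ be the probability density on $G^0$ proportional to $e^{-\kappa|g|}$. Then
\begin{equation}\label{harnack}
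f(hg)\le e^{\kappa|h|}f(g).
\end{equation}

Let $A=A(M)$ be the $C^*$-algebra of elements with norm continuous orbit, and $\cA$ its dense subalgebra of $C^1$ elements. Put $\Lip(x)=\sup_{|Y|=1}\|Yx\|$, so that $\|\alpha_hx-x\|\le|h|\Lip(x)$. A finite column $v=(v_i)$ over $A$ is \emph{isometric} if $v^*v=\sum v_i^*v_i=1$. We write $v^{(k)}$ for the column of all products $v_I=v_{i_1}\cdots v_{i_k}$. If $v$ is isometric then so is $v^{(k)}$, and $\Lip(v^{(k)})\le k\Lip(v)$.

Let $\cD(M)\subseteq L^2(M)$ be the space of $C^1$ vectors, and let $\|\nabla\zeta\|^2=\sum\|X_j\zeta\|^2$. The Laplacian $\Delta=-\sum X_j^2$ is essentially selfadjoint on smooth vectors \cite{Ne}, and $D^2-\Delta\otimes1$ has order one. Hence $D$ is selfadjoint on the tensor product of $\cD(M)$ with the spinor space.

\begin{dfn}
The action is \emph{elliptic} if $D$ has compact resolvent, that is, if the inclusion $\cD(M)\to L^2(M)$ is compact.
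\end{dfn}

Since $\|U(w_r)\zeta-\zeta\|\le r\|\nabla\zeta\|$, ellipticity means that every $U(w)$ is compact. A bounded set of vectors on which $U_h\to1$ uniformly as $h\to e$ is then precompact. If $n=0$, ellipticity just says that $M$ is finite dimensional, so we assume $n\ge1$ in the estimates.

\begin{lem}\label{compact}
Let $\alpha$ be elliptic, let $w\in L^1(G)$, and let $\phi$ be a state on $A$.

(i) The map $\alpha(w):M\to A$ is compact, and $\phi\circ\alpha(w)$ is normal. In particular $A$ is separable and $M^G$ is finite dimensional.

(ii) If $w>0$ everywhere, the restriction of $\phi\circ\alpha(w)$ to any invariant von Neumann subalgebra has $G$-invariant support.
\end{lem}

\begin{proof}
(i) The preadjoint of $\alpha(w)$ has the form $\psi\mapsto\bar\psi=\int w'(g)\,g\psi\,dg$, and we may assume that $w'$ is a probability density. For a normal state $\psi$, the Powers--St\o rmer inequality in the standard form gives
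\begin{equation}\label{ps}
\|U_h\bar\psi^{1/2}-\bar\psi^{1/2}\|^2\le\|h\bar\psi-\bar\psi\|\le\|w'(h^{-1}\cdot)-w'\|_1 .
\end{equation}
So the vectors $\bar\psi^{1/2}$ form a precompact set, and hence so do the states $\bar\psi$. The adjoint of a compact operator is compact, and is weak$^*$-to-norm continuous on bounded sets.

(ii) Every $w''\ge0$ in $L^1(G)$ is the limit of $\min(w'',kw)$. So the support of $\phi\circ\alpha(w'')$ lies under that of $\phi\circ\alpha(w)$. Apply this to the translates of $w$.
\end{proof}

Fix a faithful normal state $\varphi_0$ and put $\varphi=\int f(g)\,g\varphi_0\,dg$. By (\ref{harnack}), $h\varphi\le e^{\kappa|h|}\varphi$. If there is an invariant faithful normal tracial state $\tau$, we take $\varphi=\tau$. The next lemma is an inequality of Faber--Krahn type which is uniform in the size of the matrices.

\begin{lem}\label{fk}
Let $\alpha$ be elliptic. There is $c>0$ with the following property for all $m\ge1$ and $0<r\le1$. Let $\psi$ be a normal state on $M\otimes M_m$ with $\|h\psi-\psi\|\le1/4$ for $h\in V_r$. Let $\rho$ be the density matrix of $\psi|_{M_m}$, and let $p$ be a projection with $\psi(p)=1$. Then
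\[
\|\rho\|\,(\varphi\otimes\Tr)(p)\ge cr^n .
\]
\end{lem}

\begin{proof}
Let $\bar\psi$ be the average of $g\psi$ over $V_1$, and let $y=\bar\psi^{1/2}\in L^2(M)\otimes L^2(M_m)$. By (\ref{ps}) there is $r_0$, independent of $m$ and $\psi$, such that $\|(U(w_{r_0})\otimes1)y-y\|\le1/8$. Approximate $U(w_{r_0})$ within $1/8$ by an operator $\sum_{i=1}^k\langle\cdot,\eta_i\rangle\zeta_i$, with $\|\eta_i\|=1$ and $\zeta_i\in M'\varphi^{1/2}$. Then $y$ is within $1/4$ of $\sum\zeta_i\otimes y_i$, where $y_i=(\langle\cdot,\eta_i\rangle\otimes1)y$.

For $t\in M_m$ we have $\|ty_i\|^2\le\|(1\otimes t)y\|^2=\Tr(\rho t^*t)$, so $y_iy_i^*\le\rho$. The vector functional of $\zeta_i$ on $M$ is at most $C\varphi$. Therefore, for $0\le z\le1$,
\begin{equation}\label{ui}
\bar\psi(z)^{1/2}\le\tfrac14+C\big(\|\rho\|(\varphi\otimes\Tr)(z)\big)^{1/2}.
\end{equation}

Cover $V_1$ by at most $Cr^{-n}$ sets $g_jV_r$ with $g_j\in V_1$. Then $\bar\psi$ is within $1/4$ of a convex combination of the $g_j\psi$. Put $p_j=\alpha_{g_j}(p)$, $s=\sum p_j$ and $z=3s(1+3s)^{-1}$. Operator monotonicity gives $z\ge\frac34p_j$ for each $j$, so $\bar\psi(z)\ge1/2$. Also $z\le3s$, so $(\varphi\otimes\Tr)(z)\le Cr^{-n}(\varphi\otimes\Tr)(p)$. Now use (\ref{ui}).
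\end{proof}

\begin{prop}\label{finite}
If $\alpha$ is elliptic then $M$ is finite.
\end{prop}

\begin{proof}
Suppose that $A$ has no tracial state. By \cite[Lemma 2.1]{Ha2} there is then an isometric column $v$ with $\lambda=\|\sum v_iv_i^*\|<1$. After approximating $v$ and multiplying by $(v^*v)^{-1/2}$, we may assume that its entries lie in $\cA$. The state $\psi(x)=\varphi(v^{(k)*}xv^{(k)})$ is carried by the projection $p=v^{(k)}v^{(k)*}$, and $(\varphi\otimes\Tr)(p)\le\lambda^k$. Also $\|h\psi-\psi\|\le Ck|h|$ for $h\in V_1$. Lemma \ref{fk} gives $\lambda^k\ge ck^{-n}$ for all $k$, which is false.

So $A$ has a tracial state $\phi$. By Lemma \ref{compact}, $\phi\circ\alpha(w_1)$ is a normal state on $M$. It is tracial on $A$, hence on $M$. The properly infinite central summand of $M$ is invariant and carries an elliptic action. Since it has no tracial state, it is zero.
\end{proof}

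\section{Reduction to factors}

If a closed subgroup $H$ acts on $N$ by $\beta$, then $\Ind_H^GN$ is the algebra of bounded measurable functions $F:G\to N$ with $F(gh)=\beta_h^{-1}F(g)$. The group $G$ acts on it by left translation. When $G/H$ is compact, $A(\Ind_H^GN)$ consists of the continuous such functions with values in $A(N)$. It is thus the algebra of sections of a locally trivial bundle over $G/H$ with fibre $A(N)$.

\begin{prop}\label{induce}
An action is elliptic if and only if it is a finite direct sum of actions $\Ind_H^GN$, where $G/H$ is compact and $H$ acts elliptically on a finite factor $N$.
\end{prop}

\begin{proof}
First let $M=\Ind_H^GN$ with $G/H$ compact. Then $L^2(M)$ is the representation induced from $L^2(N)$. Over a coordinate patch $O\subseteq G/H$, a smooth local section identifies it with $L^2(O)\otimes L^2(N)$. Consider the generators of $G$ on the one hand, and the coordinate derivatives together with the generators of $H$ on the other. Each family consists of linear combinations of the other family and the identity, with smooth coefficients. So, for vectors supported in a fixed compact subset of $O$, the norm of $\cD(M)$ is equivalent to that of
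\[
\big(W^{1,2}(O)\otimes L^2(N)\big)\cap\big(L^2(O)\otimes\cD(N)\big).
\]
If $N$ is elliptic, Rellich's theorem and a partition of unity show that $M$ is elliptic. The converse follows by considering vectors $\chi\otimes\zeta$ with a fixed bump function $\chi$.

Now let $\alpha$ be any elliptic action. Since $M^G$ is finite dimensional, we may assume that $G$ is ergodic on the centre $Z(M)$. Write $A\cap Z(M)=C(\Omega)$; this algebra is weakly dense in $Z(M)$. Fix a probability density $w>0$ on $G$. For $\omega\in\Omega$, Lemma \ref{compact} shows that $\omega\circ\alpha(w)$ is a faithful normal state on $Z(M)$. The corresponding measure on $\Omega$ is carried by the orbit of $\omega$. Any two of these measures are equivalent, so there is only one orbit. Hence $\Omega=G/H$ is compact and $Z(M)=L^\infty(G/H)$.

By Takesaki's imprimitivity theorem \cite[\S10]{Ta}, an action whose centre contains an equivariant copy of $L^\infty(G/H)$ is induced from $H$. So $M=\Ind_H^GN$. The algebra $N$ is a factor because $L^\infty(G/H)$ is the whole centre. It is finite by Proposition \ref{finite}, and elliptic by the first paragraph.
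\end{proof}

\section{Estimates in the presence of a trace}

In this section $G$ is connected and acts elliptically on $N$, preserving a faithful normal tracial state $\tau$. The norms of $L^1(N,\tau)$ and $L^2(N,\tau)$ are written $\|\cdot\|_1$ and $\|\cdot\|_2$.

\begin{lem}\label{ultra}
For $w\in C_c(G)$ and $x\in L^1(N)$ we have $\|\alpha(w)x\|\le C\|w\|_\infty\|x\|_1$, where $C$ depends only on a compact set containing the support of $w$. The map $\alpha(w):L^1(N)\to A$ is compact.
\end{lem}

\begin{proof}
For the estimate it suffices to prove $\|\alpha(f)a\|\le C\tau(a)$ for $a\in N_+$. Put $x=\alpha(f)a$ and normalize so that $\|x\|=1$. By (\ref{harnack}), $\|\alpha_hx-x\|\le C|h|$ for $h\in V_1$. Let $p_t$ be the spectral projection of $x$ for $(t,\infty)$. Put $m(t)=\tau(p_t)$ and $y=(x-t)_+$.

Write $x'=\alpha_hx$. Let $\sigma$ be the measure on $\mathbb R^2$ given by $\sigma(B\times B')=\tau(1_B(x)1_{B'}(x'))$. Then
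\begin{align*}
\|\alpha_hy-y\|_2^2&\le\int_{\max(s,s')>t}|s-s'|^2d\sigma\\
&\le\|p_t(x-x')\|_2^2+\|(x-x')\alpha_h(p_t)\|_2^2\le C|h|^2m(t).
\end{align*}
For $0<t<t'<1$ we have $\|y\|_2^2\ge(t'-t)^2m(t')>0$. Thus Lemma \ref{fk} applies to the vector state of $y/\|y\|_2$, with $p=p_t$ and $r=c(t'-t)(m(t')/m(t))^{1/2}$. It gives
\[
m(t')\le C(t'-t)^{-2}m(t)^{1+2/n}.
\]
The numbers $m_j=m(\frac34-2^{-j-2})$ therefore satisfy $m_{j+1}\le C4^jm_j^{1+2/n}$. If $m_0$ were smaller than a fixed constant $c_0$, this would force $m_j\to0$. That is impossible, as $m(3/4)>0$. Hence $\tau(a)=\tau(x)\ge c_0/2$.

Finally, $w_r*w\to w$ uniformly. So $\alpha(w)$ is the norm limit of the maps $\alpha(w_r)\alpha(w):L^1(N)\to A$, which are compact by Lemma \ref{compact}.
\end{proof}

\begin{lem}\label{width}
For each $L\ge1$ there is a subspace of $A$ of dimension at most $CL^{n(n+1)}$ which comes within $1/2$, in norm, of every $x\in\cA$ with $\Lip(x)\le L$.
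\end{lem}

\begin{proof}
For $R\ge1$ let $P_R$ be the spectral projection of $\Delta$ for $[0,R^2]$. Let $e$ be the column formed by an orthonormal basis $e_1,\dots,e_m$ of its range. The vector state of $m^{-1/2}e$ on $N\otimes M_m$ has $\rho=1/m$. It is carried by the left support of $e$, whose trace is at most $1$. Lemma \ref{fk} with $r=1/(8R)$ gives $m\le CR^n$.

Now take $r=1/(4L)$. Then $\|x-\alpha(w_r)x\|\le1/4$, and Lemma \ref{ultra} gives $\|\alpha(w_r)(1-P_R)x\|\le CL^{n+1}/R$. So the range of $\alpha(w_r)P_R$ has the required property when $R$ is a large multiple of $L^{n+1}$.
\end{proof}

\begin{lem}\label{simple}
If $N$ is a factor then $A$ is simple.
\end{lem}

\begin{proof}
Let $I$ be a proper closed ideal and $\phi$ a state vanishing on it. The normal state $\phi\circ\alpha(w_r)$ vanishes on the ideal $J=\bigcap_{g\in V_r}\alpha_g^{-1}(I)$. Since $N$ is a factor, $J=0$. The resulting homomorphism $A\to C(V_r,A/I)$ is therefore isometric, that is, $\|a\|=\sup_{g\in V_r}\|\alpha_g(a)+I\|$. Letting $r\to0$ gives $I=0$.
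\end{proof}

\section{Frequencies of almost central elements}

In this section and the next, $G$ is connected and acts elliptically on a finite factor $N$. We write $\g_\infty$ for the intersection of the lower central series of $\g$, and $h\xi=\xi\circ\Ad h^{-1}$ for the coadjoint action.

\medskip\noindent{\bf Analytic elements.} For an element or column $x$ with $\|x\|\le1$, let $\ell(x)$ be the least number such that $\|Y^kx\|\le k!\,\ell(x)^k$ for all unit vectors $Y\in\g$ and all $k\ge1$. This is finite when $x$ is analytic for the action. Analytic vectors are dense in every Banach space representation of $G$ \cite{Ne}, in particular in $\cA$ with its $C^1$ norm. The analytic elements form a $*$-algebra which is stable under holomorphic functional calculus. For unitaries,
\[
\ell(u^*)=\ell(u),\qquad\ell(uu')\le\ell(u)+\ell(u'),\qquad\ell(\alpha_gu)\le e^{\kappa|g|}\ell(u).
\]

\noindent{\bf The form $Q$.} Choose analytic unitaries $u_1,u_2,\dots$ generating $A$, and probabilities $\pi_l>0$ with $\sum\pi_l\,\ell(u_l)^{1/2}<\infty$. Let $\mu$ be the law of $\alpha_g(u_l)^{\pm1}$, where $g$ has density $f$, the index $l$ has law $(\pi_l)$, the sign is fair, and all three are independent. Then
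\begin{equation}\label{mu}
\alpha_h\mu\le e^{\kappa|h|}\mu,\qquad\mu(\ell>L)\le CL^{-1/2}.
\end{equation}
Define a bounded quadratic form on $L^2(N)$ by
\[
Q(a)=\int\|[u,a]\|_2^2\,d\mu(u).
\]
We have $Q(a^*)=Q(a)$ and $Q(\alpha_ha)\le e^{\kappa|h|}Q(a)$.

\medskip\noindent{\bf Pairs.} Let $\kk$ be an ideal of $\g$ with orthonormal basis $(Y_j)$. A \emph{pair} for $\kk$ is an element $a\in\cA$ with $\|a\|_2=1$, together with a frequency $\xi\in\kk^*$. Its spread is
\[
S(a,\xi)=\sum_j\|Y_ja-i\xi(Y_j)a\|_2^2 .
\]
Unless otherwise stated, $\kk=\g$. For columns, $\|\cdot\|_2^2$, $Q$ and $S$ are summed over the entries.

\begin{lem}\label{flat}
Suppose $\|a_k\|_2=1$ and $Q(a_k)\to0$. Then $\|[x,a_k]\|_2\to0$ for all $x\in A$. Moreover $\|\alpha(w)(a_ka_k^*)-1\|\to0$ for every probability density $w\in C_c(G)$.
\end{lem}

\begin{proof}
Every norm neighbourhood of $u_l$ has positive measure, and the function $u\mapsto\|[u,a_k]\|_2$ is $2$-Lipschitz. The first assertion follows. Hence $\|[x,a_ka_k^*]\|_1\to0$ for $x\in A$. By dominated convergence the same holds for $\alpha(w)(a_ka_k^*)$. This sequence is precompact in $A$ by Lemma \ref{ultra}. Every limit point is central and has trace $1$.
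\end{proof}

\begin{lem}\label{local}
Let $b$ be a column over $\cA$ with $\|b\|_2=1$ and $S(b,0)\le R^2$, where $R\ge1$ and $S$ refers to an ideal $\kk$. There is a random pair $(a,\xi)$ for $\kk$ such that
\[
\E\,Q(a)\le CQ(b),\qquad\E\,S(a,\xi)\le CR,
\]
and, for all $\xi_0\in\kk^*$ and all unit vectors $X\in\kk$,
\begin{align*}
(\E|\xi-\xi_0|^2)^{1/2}&=S(b,\xi_0)^{1/2}+O(R^{1/2}),\\
\E\,\xi(X)&=\langle-iXb,b\rangle+O(R^{1/2}).
\end{align*}
\end{lem}

\begin{proof}
Put $t=R^{-1/2}$. Let $\chi$ be a real smooth function on $\kk$, supported in $|Y|\le t$, with $\|\chi\|_2=1$ and $\|\nabla\chi\|_2\le C/t$. Put $F(Y)=\chi(Y)\alpha_{\exp Y}(b)$, and let $\widehat F$ be its unitary Fourier transform. The entries $\widehat F_l(\xi)$ lie in $\cA$. Choose $(l,\xi)$ with probability $\|\widehat F_l(\xi)\|_2^2\,d\xi$, and let $a$ be $\widehat F_l(\xi)$ normalized. By Plancherel's theorem,
\[
\E\,Q(a)=\int Q(F(Y))\,dY\le e^\kappa Q(b).
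\]

For a unit vector $X\in\kk$, both $X\alpha_{\exp Y}(b)$ and $\partial_X\alpha_{\exp Y}(b)$ have the form $\alpha_{\exp Y}(X'b)$, with $X'\in\kk$ and $|X'-X|\le C|Y|$. Consequently the three functions
\[
XF,\qquad\partial_XF,\qquad\chi(Y)\alpha_{\exp Y}(Xb)
\]
differ in $L^2$ by $O(t^{-1}+tR)=O(R^{1/2})$. The Fourier transform commutes with $X$ and turns $\partial_X$ into multiplication by $i\xi(X)$. The remaining assertions now follow from Plancherel's theorem.
\end{proof}

The next lemma is the commutator step. Its constant does not depend on $O$, and this is where factoriality is essential.

\begin{lem}\label{comm}
There is a constant $C$ with the following property. For every nonempty open set $O\subseteq V_1$ there is $\varepsilon>0$ such that, for each pair $(a,\xi)$ with $Q(a)\le\varepsilon$, there are $h\in O$ and a pair $(a',h\xi-\xi)$ with
\[
Q(a')\le CQ(a),\qquad S(a',h\xi-\xi)\le CS(a,\xi).
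\]
\end{lem}

\begin{proof}
Take a probability density $w\in C_c(O)$, and let $\check w$ be the density of $h^{-1}$ when $h$ has density $w$. By Lemma \ref{flat}, if $\varepsilon$ is small then $\alpha(w)(aa^*)$ and $\alpha(\check w)(aa^*)$ lie between $1/2$ and $3/2$. For $y\in N$ the integrals
\begin{equation}\label{holder}
\int w(h)\|y^*\alpha_h(a)\|_2^2\,dh,\qquad\int w(h)\|a^*\alpha_h(y)\|_2^2\,dh
\end{equation}
equal $\tau(yy^*\alpha(w)(aa^*))$ and $\tau(yy^*\alpha(\check w)(aa^*))$. So both lie between $\frac12\|y\|_2^2$ and $\frac32\|y\|_2^2$.

Put $b_h=a^*\alpha_h(a)$. Then $\int w(h)\|b_h\|_2^2\,dh\ge1/2$. We have
\[
[u,b_h]=[u,a^*]\alpha_h(a)+a^*\alpha_h([\alpha_h^{-1}u,a]).
\]
In the second term integrate first over $u$, using (\ref{mu}). Then (\ref{holder}) gives $\int w(h)Q(b_h)\,dh\le CQ(a)$.

Next put $r(X)=Xa-i\xi(X)a$. Then
\[
Xb_h-i(h\xi-\xi)(X)b_h=r(X)^*\alpha_h(a)+a^*\alpha_h\big(r(\Ad h^{-1}X)\big).
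\]
Expand $\Ad h^{-1}X$ in the basis of $\g$; the coefficients are bounded on $V_1$. Then (\ref{holder}) gives $\int w(h)S(b_h,h\xi-\xi)\,dh\le CS(a,\xi)$. Markov's inequality, for the probability measure proportional to $w(h)\|b_h\|_2^2\,dh$, now provides an $h$ for which $a'=b_h/\|b_h\|_2$ satisfies both bounds.
\end{proof}

\begin{prop}\label{zass}
Let $\gamma>0$, and let $(a_k,\xi_k)$ be pairs with
\[
|\xi_k|\to\infty,\qquad S(a_k,\xi_k)=o(|\xi_k|^2),\qquad Q(a_k)\le|\xi_k|^{-\gamma}.
\]
If $\xi_k/|\xi_k|\to\xi_\infty$, then $\xi_\infty$ vanishes on $\g_\infty$.
\end{prop}

\begin{proof}
Suppose not. The span of the subspaces $(\ad Y)^n\g$, $Y\in\g$, is an ideal. The quotient by it is nilpotent by Engel's theorem, so it contains $\g_\infty$. Hence there is a unit vector $Y$ such that $T=-(\ad Y)^t$ satisfies $T^n\xi_\infty\ne0$.

Write $\g^*=W_0\oplus W_1$, with $T$ nilpotent on $W_0$ and invertible on $W_1$. Choose norms such that $\|T\zeta\|\ge\lambda\|\zeta\|$ on $W_1$ and $\|T\zeta\|\le\frac\lambda2\|\zeta\|$ on $W_0$, for some $\lambda>0$. After rescaling the norm on $W_0$, the open cone
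\[
\Gamma=\{\zeta_0+\zeta_1:\|\zeta_0\|<\|\zeta_1\|\}
\]
contains $\xi_\infty$. The map $T$ sends $\overline\Gamma\setminus\{0\}$ into $\Gamma$. By compactness there are $\rho>0$ and $\Lambda\ge1$ such that
\begin{equation}\label{cone}
\xi\in\Gamma,\ |\zeta-T\xi|\le\rho|\xi|\quad\Longrightarrow\quad\zeta\in\Gamma,\ \Lambda^{-1}|\xi|\le|\zeta|\le\Lambda|\xi| .
\end{equation}

Let $\eta,\delta\in(0,1/2)$, to be fixed below. Call a pair \emph{admissible} if $\xi\in\Gamma$, $|\xi|\ge1$ and $S(a,\xi)\le\eta^2|\xi|^2$. Given such a pair, Lemma \ref{local} with $R=2|\xi|$ and Markov's inequality give a pair $(a',\xi')$ with
\[
Q(a')\le CQ(a),\qquad S(a',\xi')\le C|\xi|,\qquad|\xi'-\xi|\le C(\eta|\xi|+|\xi|^{1/2}).
\]
Suppose that $Q(a)$ is below a threshold depending on $\delta$. Apply Lemma \ref{comm} to $(a',\xi')$, taking for $O$ the open ball of radius $\delta^2$ about $\exp\delta Y$. We obtain a pair $(a'',\xi'')$ with
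\begin{gather*}
Q(a'')\le C_0Q(a),\qquad S(a'',\xi'')\le C_0|\xi|,\\
|\delta^{-1}\xi''-T\xi|\le C_0(\eta+\delta+|\xi|^{-1/2})|\xi|,
\end{gather*}
where $C_0$ does not depend on $\eta$ or $\delta$.

Now fix $\eta$ and $\delta$ so small that
\[
C_0(\eta+\delta)\le\rho/2,\qquad\Lambda\delta\le1/2,\qquad C_0(\Lambda\delta)^{\gamma/2}\le1 .
\]
By (\ref{cone}) there is $R_0$ such that, whenever $|\xi|\ge R_0$, the new pair is admissible and
\[
|\xi''|\le|\xi|/2,\qquad Q(a'')|\xi''|^{\gamma/2}\le Q(a)|\xi|^{\gamma/2}.
\]
Start from $(a_k,\xi_k)$, which is admissible for large $k$. At every stage $Q\le|\xi_k|^{-\gamma/2}$, which is below the threshold. So we can iterate until we reach an admissible pair $(b_k,\zeta_k)$ with $|\zeta_k|<R_0$.

We then have $\|\nabla b_k\|\le2R_0$ and $Q(b_k)\to0$. By ellipticity and Lemma \ref{flat}, a subsequence of $(b_k)$ converges in $L^2$ to a scalar of modulus one. But $\tau(X_jb_k)=0$, so
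\[
|\zeta_k|\,|\tau(b_k)|\le S(b_k,\zeta_k)^{1/2}\le\eta|\zeta_k| .
\]
This is a contradiction, since $\eta<1/2$.
\end{proof}

\section{Nilpotency modulo inner derivations}

We now show that an ideal which acts unboundedly on $L^2(N)$ is detected by the frequencies of Proposition \ref{zass}. The first step is to find an isometric column with a definite drift. Note that $-iv^*Xv$ is selfadjoint when $v$ is isometric.

\begin{lem}\label{drift}
Suppose some element of an ideal $\kk$ acts on $L^2(N)$ as an unbounded operator. Then there are a unit vector $X\in\kk$ and an analytic isometric column $v$ such that $-iv^*Xv$ is positive and invertible.
\end{lem}

\begin{proof}
Here pairs refer to $\kk$. There are unit vectors $b\in\cA$ with $R=S(b,0)^{1/2}$ arbitrarily large. Lemma \ref{local} gives $\E(S(a,\xi)+R)\le CR^{-1}\E|\xi|^2$, so some pair satisfies $S(a,\xi)+R\le CR^{-1}|\xi|^2$. We thus obtain pairs $(a_k,\xi_k)$ with $|\xi_k|\to\infty$ and $S(a_k,\xi_k)=o(|\xi_k|^2)$. Passing to a subsequence, there is a unit vector $X\in\kk$ with $\xi_k(X)/|\xi_k|\to1$.

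The elements $-iv^*Xv$, with $v$ an isometric column over $\cA$, form a convex set, as one sees by stacking columns. If this set contains a positive invertible element, we approximate $v$ in $C^1$ norm by an analytic column, renormalize, and are done. Otherwise the Hahn--Banach theorem gives a state $\phi$ on $A$ with $\phi(-iv^*Xv)\le0$ for all such $v$.

Taking $v=e^{itx}$, with $x=x^*$ and $t\to0$ from both sides, gives $\phi(Xx)=0$. Taking the column with entries $tb$ and $(1-t^2b^*b)^{1/2}$, and letting $t\to0$, then gives
\begin{equation}\label{passive}
\operatorname{Re}\phi(-ib^*Xb)\le0\qquad(b\in\cA).
\end{equation}

Let $w\in C_c(G)$ be a probability density supported so near $e$ that $(h\xi_k)(X)\ge|\xi_k|/2$ on its support for large $k$. Put $x_k=\alpha(w)(a_k^*a_k)$ and $r_k(Y)=Ya_k-i\xi_k(Y)a_k$. Fix $y\in\cA$. For $b=\alpha_h(a_k)y$ we have
\begin{align*}
-ib^*Xb={}&(h\xi_k)(X)\,y^*\alpha_h(a_k^*a_k)y-iy^*\alpha_h\big(a_k^*r_k(\Ad h^{-1}X)\big)y\\
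&-iy^*\alpha_h(a_k^*a_k)Xy .
\end{align*}
Integrate against $w$. By Lemma \ref{ultra}, the integrals of the last two terms have norm $o(|\xi_k|)$. So (\ref{passive}) gives $\phi(y^*x_ky)\to0$.

By Lemma \ref{ultra} again, $(x_k)$ has a limit point $x\in A_+$, and $\tau(x)=1$. Since $\phi(y^*xy)=0$ for all $y$, the element $x$ lies in the kernel of the GNS representation of $\phi$. This contradicts Lemma \ref{simple}.
\end{proof}

The columns $v^{(k)}$ have frequency of order $k$ in the direction $X$. A recurrence argument will show that some of them have an almost central part which is at worst polynomially small.

\begin{prop}\label{exist}
Let $X$ and $v$ be as in Lemma \ref{drift}. There are $\gamma>0$ and pairs $(a_k,\xi_k)$ which satisfy the hypotheses of Proposition \ref{zass}, with $\xi_\infty(X)>0$.
\end{prop}

\begin{proof}
Let $L$ be a large integer, and put $q=2n(n+1)$. Let $\nu$ be the probability measure which is the sum of $\frac12\mu|_{\{\ell\le L\}}$ and an atom at $1$. Define $\Theta(y)=\int u^*yu\,d\nu(u)$, acting entrywise on columns. On $L^2(N)$ we have $0\le\Theta\le1$, and by (\ref{mu})
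\begin{equation}\label{theta}
Q(y)\le4\langle(1-\Theta)y,y\rangle+CL^{-1/2}\|y\|_2^2 .
\end{equation}
Let $W_1,W_2$ be independent products of $L$ independent unitaries of law $\nu$, and put $W=W_1^*W_2$. Then $\Theta^{2L}(y)=\E\,W^*yW$ and $\ell(W_i)\le L^2$.

\smallskip
(i) \emph{Recurrence.} Let $\phi$ be a state on $A$ invariant under the unital completely positive map $\Psi(x)=\sum v_i^*xv_i$. On the GNS space of $\phi$, this map induces a contraction $T$ fixing $\widehat1$. By Lemma \ref{width}, the unit vector $\widehat W_1$ always lies within $1/2$ of a fixed subspace of dimension $d\le CL^q$. Let $\sigma$ be the expectation of the rank one projection onto $\widehat W_1$. Its compression to this subspace has trace at least $3/4$. Hence
\[
\E|\phi(W)|^2=\Tr\sigma^2\ge\beta:=9/(16d).
\]
For $k\ge0$ put
\[
F(k)=\E\langle T^k\widehat W,\widehat W\rangle=\sum_I\E\,\phi(W^*v_I^*Wv_I)=\phi\big(\Theta^{2L}(v^{(k)})^*v^{(k)}\big).
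\]
Dilating $T$ to a unitary shows that $F(k)=\int z^kd\lambda(z)$ for a probability measure $\lambda$ on the circle with $\lambda(\{1\})\ge\beta$. With $J=\lceil2/\beta\rceil$ we get
\[
\beta J^2\le\int\Big|\sum_{j=0}^{J-1}z^{jL^3}\Big|^2d\lambda\le J+J^2\max_{1\le j<J}|F(jL^3)| .
\]
So $|F(K)|\ge\beta/2$ for some integer $K$ with $L^3\le K\le CL^{q+3}$. Put
\[
b=\Theta^{2L}(v^{(K)}).
\]
Then $\beta/2\le\|b\|\le1$ and $\Lip(b)\le CK$. For $r=c\beta^2/K$ it follows that $\|\alpha(w_r)(b^*b)\|\ge\beta^2/8$. Lemma \ref{ultra} now gives
\begin{equation}\label{lower}
\|b\|_2^2\ge L^{-C}.
\end{equation}
Let $b_0=b/\|b\|_2$.

\smallskip
(ii) \emph{Centrality.} The numbers $m_j=\langle\Theta^jv^{(K)},v^{(K)}\rangle$ are the moments of a probability measure on $[0,1]$, and $m_{4L}=\|b\|_2^2$. By Jensen's inequality and (\ref{lower}),
\[
\langle\Theta b_0,b_0\rangle=m_{4L+1}/m_{4L}\ge m_{4L}^{1/(4L)}\ge1-CL^{-1}\log L .
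\]
Thus (\ref{theta}) gives $Q(b_0)\le CL^{-1/2}$.

\smallskip
(iii) \emph{Frequency.} Put $s=1/(4L^2)$, so that $sK\ge L/4$. For a unit vector $Y\in\g$ define $e^{isY}x$ by its power series. On elements for which the series converges absolutely, this operation is multiplicative and agrees with the spectral calculus of $-iY$ on $L^2(N)$. We have $\|e^{isY}W\|\le2$, $\|e^{isY}W^*\|\le2$ and $\|e^{isY}v\|\le e^{Cs}$. Also
\[
(e^{isX}v)^*(e^{isX}v)=1+2is\,v^*Xv+O(s^2),
\]
so $\|e^{isX}v\|\le e^{-cs}$. Multiplicativity and (\ref{lower}) give
\[
\|e^{isX}b_0\|_2\le4L^Ce^{-csK},\qquad\|e^{\pm isY}b_0\|_2\le4L^Ce^{CsK}.
\]
The factor $4L^C$ is $e^{o(sK)}$. Applying Jensen's inequality to the spectral measure of $-iX$, the first estimate gives $\langle-iXb_0,b_0\rangle\ge cK/2$. The second shows that the spectral measure of $-iY$ gives mass at most $e^{-2st}$ to the set $\{|x|>C'K+t\}$, for a fixed $C'$ and all $t\ge0$. Hence $\|\nabla b_0\|\le CK$.

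\smallskip
(iv) \emph{Selection.} Apply Lemma \ref{local} to $b_0$ with $\kk=\g$. Then $\E\,\xi(X)\ge cK$ and $\E|\xi|^2\le CK^2$. So $\xi(X)\ge cK/2$ with probability bounded below independently of $L$. By Markov's inequality, some pair satisfies
\[
\xi(X)\ge cK/2,\qquad|\xi|\le CK,\qquad S(a,\xi)\le CK,\qquad Q(a)\le CL^{-1/2}.
\]
Since $K\le CL^{q+3}$, we have $Q(a)\le|\xi|^{-\gamma}$ for $\gamma=1/(2q+7)$ and large $L$. Let $L\to\infty$ along a subsequence for which $\xi/|\xi|$ converges.
\end{proof}

\begin{thm}\label{nil}
Let a connected Lie group act elliptically on a factor $N$. Then $N$ is finite, and for each $X\in\g_\infty$ there is a skew-adjoint $h_X\in\cA$ with $\alpha_{\exp tX}=\Ad e^{th_X}$.
\end{thm}

\begin{proof}
Finiteness is Proposition \ref{finite}. By Lemma \ref{drift} for $\kk=\g_\infty$, and Propositions \ref{exist} and \ref{zass}, every $X\in\g_\infty$ is bounded on $L^2(N)$. So $u\mapsto X(u)u^*$ is a bounded cocycle for the conjugation action of the unitary group of $\cA$ on $L^2(N)$. It is therefore a coboundary, which means that $X=[h_X,\cdot]$ on $\cA$ for some $h_X\in L^2(N)$.

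The condition $\tau(h_X)=0$ makes $h_X$ unique. Hence $h_X$ is skew-adjoint, depends linearly on $X$, and satisfies $U_gh_X=h_{\Ad g\,X}$. The $h_X$ thus span a finite dimensional subrepresentation, on which $U(w_r)$ is invertible for small $r$. By Lemma \ref{ultra} they belong to $\cA$.
\end{proof}

\section{Quantum nilmanifolds and the structure theorem}

Let $K$ be a simply connected nilpotent Lie group with lower central series $K=K_1\supseteq K_2\supseteq\cdots$ and corresponding Lie algebras $\kk_j$. If $K$ acts on a unital $C^*$-algebra $B$, put $B_j=B^{K_{j+1}}$. Then $B_j=B$ for large $j$.

\begin{dfn}
The algebra $B$ is a \emph{quantum nilmanifold} for $K$ if $B_0=\mathbb C$ and, for each $j\ge1$:

(a) the image of $K_j$ in the automorphism group of $B_j$ is a torus $T_j$;

(b) for every character $\chi$ of $T_j$, the spectral subspace $B_j(\chi)$ satisfies $\overline{\operatorname{span}}\,B_j(\chi)B_j(\chi)^*=B_{j-1}$.
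\end{dfn}

Thus $B_j$ is a noncommutative principal $T_j$-bundle over $B_{j-1}$. The commutative examples are the compact nilmanifolds. For a quantum Heisenberg manifold, $B_1=C(\mathbb T^2)$ and $T_2$ is the central circle; compare \cite{AEE}.

\begin{prop}\label{tower}
Let $K$ act on a von Neumann algebra $P$, preserving a faithful normal tracial state. The action is ergodic and elliptic if and only if $B=A(P)$ is a quantum nilmanifold.
\end{prop}

\begin{proof}
Suppose that the action is ergodic and elliptic. On $L^2(B_j)$ the group $K_j$ commutes with $K$, so it preserves the finite dimensional eigenspaces of $\Delta$. Therefore $L^2(B_j)$ is a sum of weight spaces, with weights in a set $\Sigma_j\subseteq(\kk_j/\kk_{j+1})^*$. Applying the maps $\alpha(w_r)$ and Lemma \ref{ultra}, we see that each $\chi\in\Sigma_j$ has a nonzero weight space $B_j(\chi)$ in $B_j$. These spaces span a dense subspace, and $B_j(0)=B_{j-1}$.

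For $\chi\in\Sigma_j$, the closed span of $B_j(\chi)B_j(\chi)^*$ is a nonzero invariant ideal of $B_{j-1}$. If $x$ is a nonzero positive element of it, the ideal contains $\alpha(f)x$. By Lemma \ref{compact}(ii) and ergodicity, every state is strictly positive on $\alpha(f)x$, so this element is invertible. The ideal is therefore $B_{j-1}$. In particular $\Sigma_j$ is a group.

It remains to show that $\Sigma_j$ is discrete, for then $K_j$ acts through the dual torus. A vector of weight $\chi\in\Sigma_1$ is an eigenvector of $\Delta$ with eigenvalue $|\chi|^2$, so $\Sigma_1$ is discrete. Let $j\ge2$ and suppose that $\Sigma_{j-1}$ is discrete. Then there are $Z_1,\dots,Z_m$ spanning $\kk_{j-1}$ modulo $\kk_j$ such that each $\exp Z_k$ acts trivially on $B_{j-1}$.

Fix $k$ and $\chi\in\Sigma_j$, and put $\beta=\alpha_{\exp Z_k}$. Choose $s_l\in B_j(\chi)$ with $\sum s_ls_l^*=1$, and put $z=\sum\beta(s_l)s_l^*\in B_{j-1}$. For $a\in B_j(\chi)$ we have $s_l^*a\in B_{j-1}$, and hence $\beta(a)=za$. This property determines $z$, and $z\ne0$. For $g=\exp Y$ we have
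\[
g\exp(Z_k)g^{-1}\equiv\exp Z_k\,\exp[Y,Z_k]\pmod{K_{j+1}},
\]
and so
\[
\alpha_{\exp Y}(z)=e^{i\chi([Y,Z_k])}z .
\]
Thus $\chi([\,\cdot\,,Z_k])\in\Sigma_1$. The linear map $\chi\mapsto(\chi([\,\cdot\,,Z_k]))_k$ is injective on $(\kk_j/\kk_{j+1})^*$, and it sends $\Sigma_j$ into the discrete set $\Sigma_1^m$. So $\Sigma_j$ is discrete.

Conversely, let $B$ be a quantum nilmanifold. Ergodicity is clear. Suppose by induction that the $C^1$ vectors of $L^2(B_{j-1})$ embed compactly. For each $\chi$ we can choose the finitely many $s_l$ above to be $C^1$ elements. Then $a\mapsto(s_l^*a)_l$ is an isometry from $L^2(B_j(\chi))$ into a finite multiple of $L^2(B_{j-1})$, and it is bounded for the $C^1$ norms. So the embedding is compact on each weight space. The weights form a discrete set, and $\|\nabla a\|\ge|\chi|\,\|a\|_2$ on the weight space of $\chi$. Hence the embedding is compact on $L^2(B_j)$.
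\end{proof}

\begin{thm}\label{main}
Let a Lie group $G$ act on a von Neumann algebra $M$. The operator $D$ has compact resolvent if and only if the action is a finite direct sum of actions $\Ind_H^GN$ with the following properties.

(i) $H$ is a closed subgroup with $G/H$ compact, and it acts on the finite factor $N$.

(ii) The ideal $\h_\infty$ of the Lie algebra $\h$ of $H$ acts on $N$ by bounded inner derivations.

(iii) Let $\kk$ be a Cartan subalgebra of $\h$, and $K$ the corresponding simply connected nilpotent group. There is a $K$-invariant projection $p$, full in $A(N)$, such that $pA(N)p$ is a quantum nilmanifold for $K$.
\end{thm}

\begin{proof}
By Proposition \ref{induce} it suffices to show that an action of $H$ on a finite factor is elliptic if and only if (ii) and (iii) hold. We have $\h=\kk+\h_\infty$. So, under (ii), the groups $H$ and $K$ have the same continuous elements and the same $C^1$ vectors, with equivalent norms. In particular one acts elliptically if and only if the other does.

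Suppose that the action is elliptic. Then (ii) is Theorem \ref{nil}. By Lemma \ref{compact}, $N^K$ is finite dimensional; let $p$ be a minimal projection in it. The action of $K$ on $pNp$ is ergodic and elliptic, so Proposition \ref{tower} applies. The projection $p$ is full by Lemma \ref{simple}.

Conversely, assume (ii) and (iii). By Proposition \ref{tower}, $K$ acts elliptically on $pNp$. Since $p$ is full, there are $C^1$ elements $s_1,\dots,s_m\in A(N)p$ with $\sum s_ls_l^*=1$. The map $a\mapsto(s_k^*as_l)_{k,l}$ is an isometry from $L^2(N)$ into $L^2(pNp,\tau)^{m^2}$, and it is bounded for the $C^1$ norms. Hence the action on $N$ is elliptic.
\end{proof}

\begin{rem}
The proof of (iii) works for any nilpotent subalgebra $\kk$ with $\kk+\h_\infty=\h$. The fibre $A(N)$ is simple, and it is the endomorphism algebra of the equivariant finitely generated projective module $A(N)p$ over the quantum nilmanifold. We do not attempt to list the towers up to isomorphism.
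\end{rem}

\section{Some consequences}

\begin{cor}\label{nuclear}
If $D$ has compact resolvent, then $A(M)$ is nuclear, satisfies the universal coefficient theorem, and has finitely generated $K$-theory. The algebra $M$ is finite and injective.
\end{cor}

\begin{proof}
Split each torus $T_j$ into circles. A quantum nilmanifold is then obtained from $\mathbb C$ by finitely many crossed products by imprimitivity bimodules \cite[Theorem 3.1]{AEE}. These are Cuntz--Pimsner algebras. Nuclearity, the universal coefficient theorem and finite generation of $K$-theory pass from the separable nuclear coefficient algebra to such an algebra \cite[Sections 7 and 8]{Ka}. They also pass to Morita equivalent algebras and, by Mayer--Vietoris, to locally trivial bundles over compact manifolds. Theorem \ref{main} now gives the first statement. The weak closure of a nuclear $C^*$-algebra is injective.
\end{proof}

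An ergodic action of a compact group has finite multiplicities \cite[Proposition 2.1]{HLS}, so all the operators $U(w)$ are compact. The next statement therefore extends the main theorem of \cite{HLS}.

\begin{cor}
Let a locally compact group $G$ act on $M$, and suppose that $U(w)$ is compact for every $w\in L^1(G)$. Then $M$ is finite and injective. If the action is ergodic, an invariant normal state is necessarily a trace.
\end{cor}

\begin{proof}
By the Gleason--Yamabe theorem, $G$ has an open subgroup $G'$ with compact normal subgroups $F_i$, decreasing to $\{e\}$, such that each $G'/F_i$ is a Lie group. The expectation onto $M^{F_i}$ embeds $L^2(M^{F_i})$ equivariantly in $L^2(M)$. So $G'/F_i$ acts elliptically, and $M^{F_i}$ is finite and injective. These algebras increase to $M$, which is therefore injective.

Likewise $A$ is the closure of the increasing union of the $A^{F_i}$, so it has a tracial state. The proof of Lemma \ref{compact}(i) is valid for $G$, and finiteness follows as in the last paragraph of the proof of Proposition \ref{finite}. Finally, an ergodic action has at most one invariant normal state. Its composition with the centre valued trace is another one, so the state is tracial.
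\end{proof}

\begin{cor}
A simply connected Lie group acts elliptically on some infinite dimensional factor if and only if $\dim\g/[\g,\g]\ge2$. A compact connected semisimple Lie group acts ergodically on no factor other than a matrix algebra.
\end{cor}

\begin{proof}
If $\dim\g/[\g,\g]\ge2$, the group maps onto $\mathbb R^2$. So it acts elliptically on the weak closure of an irrational rotation algebra.

Otherwise $\dim\g/\g_\infty\le1$. Given an elliptic action on a factor $N$, we may then take $\dim\kk\le1$ in the proof of Theorem \ref{main}. The quantum nilmanifold $pA(N)p$ is $\mathbb C$ or $C(\mathbb T)$. Since $pNp$ is a factor, it equals $\mathbb C$. So the finite factor $N$ is a matrix algebra. The last statement follows because ergodic actions of compact Lie groups are elliptic.
\end{proof}

\begin{rem}
Neither the base $G/H$ nor the inner derivations can be left out of Theorem \ref{main}. Let $N$ be the weak closure of an irrational rotation algebra.

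(i) For a hyperbolic matrix in $SL_2(\mathbb Z)$ with positive eigenvalues, the group $H=\mathbb R^2\rtimes\mathbb Z$ acts elliptically on $N$. Inducing to $G=\mathbb R^2\rtimes\mathbb R$ gives a noncommutative solvmanifold fibred over a circle, on which $\g_\infty=\mathbb R^2$ does not act by inner derivations. So Theorem \ref{nil} fails without factoriality.

(ii) Let $u$ be one of the two generating unitaries of $N$. The automorphisms $\Ad\exp(zu-\bar zu^*)$, $z\in\mathbb C$, are normalized by the usual action of $\mathbb T^2$. This gives an ergodic elliptic action of $\mathbb C\rtimes\mathbb T^2$ on $N$. Here $\g_\infty=\mathbb C$ acts nontrivially and is not a direct summand of $\g$.
\end{rem}

\end{document}
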